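\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{note}[thm]{Note}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\peel}{peel}
\DeclareMathOperator{\shift}{Shift}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}

\begin{document}

\title[The Bj\"orner-Kalai conjecture]{A proof of the Bj\"orner-Kalai conjecture for cell complexes}
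\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bj\"orner and Kalai determined which face numbers and Betti numbers can
occur together in a simplicial complex. They conjectured that the answer is
the same for polyhedral complexes, and more generally for regular CW
complexes with the intersection property. Algebraic shifting, on which their
proof rests, is not defined for such complexes. We apply it instead to a
simplicial model built from the link and the deletion of a vertex, and so
prove the conjecture over every field.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The \emph{shadow} $\partial\A$ of a family $\A$ of $r$-sets consists of the
$(r-1)$-sets that lie in some member of $\A$. Order the $r$-sets of positive
integers \emph{colexicographically}, so that of two sets the later one
contains the largest element of their symmetric difference. Let $\C_r(m)$
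consist of the first $m$ sets in this order, and put
$\kappa_r(m)=|\partial\C_r(m)|$. A classical theorem says that no shadow is
smaller:

\begin{thm}[Kruskal \cite{Kruskal}, Katona \cite{Katona}]\label{thm:KK}
If $\A$ is a family of $m$ sets of size $r$, then
$|\partial\A|\geq\kappa_r(m)$. Moreover,
$\partial\C_r(m)=\C_{r-1}(\kappa_r(m))$.
\end{thm}

All complexes in this paper are finite and have at least one vertex. An
\emph{$r$-face} of a complex $X$ is a closed cell of dimension $r-1$, and we
regard the empty set as the unique $0$-face. Let $f_r(X)$ be the number of
$r$-faces. Having fixed a field $F$, let
$\beta_r(X)=\dim_F\tilde H_{r-1}(X;F)$.

\begin{note}
With this indexing an $r$-face of a simplicial complex has $r$ vertices, as
in \cite{Woodroofe}. Bj\"orner and Kalai index by dimension, so their
subscripts differ from ours.
\end{note}

Given finitely supported sequences $f=(f_1,f_2,\dots)$ and
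$\beta=(\beta_1,\beta_2,\dots)$ of nonnegative integers, write
\begin{equation}\label{eq:chi}
\chi_r=\sum_{j\geq r}(-1)^{j-r}(f_j-\beta_j).
\end{equation}
The Euler-Poincar\'e formula is the statement that $\chi_1=1$. In 1988,
Bj\"orner and Kalai found all the remaining relations between $f$ and $\beta$
for simplicial complexes:

\begin{thm}[Bj\"orner-Kalai \cite{BK88}]\label{thm:BK}
There is a simplicial complex with face numbers $f$ and Betti numbers $\beta$
if and only if
\begin{equation}\label{eq:BK}
\chi_1=1\qquad\text{and}\qquad
\kappa_r(\chi_{r+1}+\beta_r)\leq\chi_r\quad\text{for all }r\geq2.
\end{equation}
\end{thm}

A CW complex is \emph{regular} if its characteristic maps are embeddings.

\begin{defn}
A regular CW complex has the \emph{intersection property} if the intersection
of any two faces is a (possibly empty) face. By a \emph{cell complex} we will
always mean a regular CW complex with this property.
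\end{defn}

Simplicial complexes, cubical complexes, and polyhedral complexes made of
convex polytopes are all cell complexes. Wegner \cite{Wegner} showed that the
Kruskal-Katona inequalities $\kappa_r(f_r)\leq f_{r-1}$ hold for every cell
complex. Bj\"orner and Kalai proposed that their own relations extend just as
far:

\begin{conjecture}[Bj\"orner-Kalai \cite{BK89}; see also
\cite{BK91,Kalai02}]\label{con:BK}
The face numbers and Betti numbers of every cell complex satisfy
\eqref{eq:BK}.
\end{conjecture}

Our purpose is to prove Conjecture \ref{con:BK}. We know of no earlier proof,
even for acyclic polyhedral complexes.

\begin{rem}
One cannot simply triangulate, since this changes the face numbers. The proof
of Theorem \ref{thm:BK} uses algebraic shifting, and the later approach of
Stanley \cite{Stanley} and Duval \cite{Duval} also depends on the exterior
face ring of a simplicial complex. Nevo \cite{Nevo} extended face rings and
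shifting to geometric meet-semilattices, but that class does not contain the
face lattice of a square.
\end{rem}

For CW complexes without the intersection property, see \cite{BK91}. A
general account of algebraic shifting is given in \cite{Kalai02}.

\medskip

Section \ref{sec:shifting} collects what we need about shifting, initial
segments, and semilattices. In Section \ref{sec:main} we prove a
combinatorial statement that is stronger than the conjecture (Theorem
\ref{thm:peel}), and deduce our main result, Theorem \ref{thm:main}. Section
\ref{sec:apps} gives consequences for acyclic complexes, convex polytopes,
cellular resolutions and covering spaces, and identifies the extremal
complexes when the number of faces is a binomial coefficient. Section
\ref{sec:questions} contains two questions, together with examples that limit
how far the main theorem can be extended.

\section*{Acknowledgements}

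Our strategy resembles Woodroofe's proof of Erd\H{o}s-Ko-Rado theorems
for simplicial complexes \cite{Woodroofe}. There, algebraic shifting is
applied at each step of an induction on the link and deletion of a vertex,
and the answer is read off at the apex of a near-cone. Lemma
\ref{lem:simplicial} and the construction in Theorem \ref{thm:main} are due
to Bj\"orner and Kalai \cite{BK88}. Lemma \ref{lem:glue} is a homological
counterpart of an inequality for shadows from
\cite{Daykin,EckhoffWegner}. The semilattice setting is that of Wegner
\cite{Wegner}, and Keevash \cite{Keevash} used recursions like those of Lemma
\ref{lem:recursion} for the ranks of inclusion matrices of hypergraphs.

\section{Shifting}\label{sec:shifting}

A family of sets of positive integers is \emph{shifted} if it is closed under
replacing an element of a set by a smaller positive integer not in that set.
Each $\C_r(m)$ is shifted. A shifted simplicial complex is in particular a
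\emph{near-cone} with apex $1$, meaning that any vertex of a face avoiding
$1$ may be traded for $1$.

We write $d$ for the boundary map of the augmented cellular chain complex
over $F$. If $\A$ is a family of $r$-sets, or of $r$-faces in a cell complex,
then $\rank\A$ denotes the dimension of the span of
$\{d\sigma:\sigma\in\A\}$. Linear algebra shows that the number $\chi_r$ of
\eqref{eq:chi} is the rank of the family of all $r$-faces, and that
\begin{equation}\label{eq:z}
z_r:=f_r-\chi_r=\chi_{r+1}+\beta_r
\end{equation}
is the dimension of the space of cycles on the $r$-faces.

For shifted families the rank can be seen at the apex:

\begin{lem}\label{lem:apex}
If $\A$ is a shifted family of $r$-sets with $r\geq1$, then $\rank\A$ is the
number of members of $\A$ that contain $1$.
\end{lem}

\begin{proof}
The boundaries of these members are independent, since $\sigma\setminus\{1\}$
occurs in $d\sigma$ and in none of the others. If $\sigma\in\A$ avoids $1$,
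then all the other $r$-subsets of $\sigma\cup\{1\}$ contain $1$ and belong to
$\A$. The relation $dd(\sigma\cup\{1\})=0$ expresses $d\sigma$ in terms of
their boundaries.
\end{proof}

\subsection{Algebraic shifting}

Kalai's \emph{exterior algebraic shifting} assigns to each simplicial complex
$\Delta$ a simplicial complex $\shift\Delta$. We use only the following
properties of this operation.

\begin{lem}[\cite{BK88}; see also \cite{Kalai02}]\label{lem:shift}
The complex $\shift\Delta$ is shifted, and has the same face numbers and the
same Betti numbers over $F$ as $\Delta$.
\end{lem}

\begin{cor}\label{cor:shiftfamily}
For every family $\A$ of $r$-sets with $r\geq1$, there is a shifted family
$\shift\A$ of $r$-sets with the same cardinality and the same rank.
\end{cor}

\begin{proof}
We may assume that $\A$ is nonempty. Let $\Delta$ be the complex of all
subsets of members of $\A$, and take the $r$-faces of $\shift\Delta$. Neither
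complex has an $(r+1)$-face, so in both the rank of the $r$-faces is
$f_r-\beta_r$.
\end{proof}

\subsection{Initial segments}

Let $\mu_r(m)$ be the number of members of $\C_r(m)$ that contain $1$. By
Lemma \ref{lem:apex} we have $\mu_r(m)=\rank\C_r(m)$. It will be convenient
to write $\C_r'(m)$ for the first $m$ of the $r$-subsets of $\{2,3,\dots\}$.
The next lemma translates between $\mu_r$ and the nondecreasing function
$\kappa_r$.

\begin{lem}\label{lem:translate}
Let $r\geq1$ and $0\leq t\leq m$. Then $t\geq\mu_r(m)$ if and only if
$\kappa_r(m-t)\leq t$.
\end{lem}

\begin{proof}
Put $\mu=\mu_r(m)$ and $z=m-\mu$. The members of $\C_r(m)$ that avoid $1$
form $\C_r'(z)$. Removing $1$ from each of the other members gives a family
$\B$ of $\mu$ sets. Since $\C_r(m)$ is shifted,
$\partial\C_r'(z)\subseteq\B$. Thus if $t\geq\mu$, then
$\kappa_r(m-t)\leq\kappa_r(z)\leq\mu\leq t$.

For the converse we show that $\B\subseteq\partial\C_r'(z+1)$. The last
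member $\sigma$ of $\C_r'(z+1)$ comes after every member of $\C_r(m)$. Let
$\tau\in\B$, and let $j\geq2$ be least with $j\notin\tau$. Any $r$-set lying
weakly between $\tau\cup\{1\}$ and $\tau\cup\{j\}$ agrees with $\tau$ above
$j$, and so omits exactly one element of $\{1,\dots,j\}$. Hence
$\tau\cup\{j\}$ is the first set after $\tau\cup\{1\}$ that avoids $1$. It
therefore comes no later than $\sigma$, which gives the inclusion. Now if
$t<\mu$, then $\kappa_r(m-t)\geq\kappa_r(z+1)\geq\mu>t$.
\end{proof}

In view of \eqref{eq:z}, the inequalities in \eqref{eq:BK} say precisely that
$\chi_r\geq\mu_r(f_r)$. We recall why this holds for families of sets.

\begin{lem}[Bj\"orner-Kalai \cite{BK88}]\label{lem:simplicial}
If $\A$ is a family of $r$-sets with $r\geq1$, then
$\rank\A\geq\mu_r(|\A|)$.
\end{lem}

\begin{proof}
Let $m=|\A|$ and $t=\rank\A$. By Corollary \ref{cor:shiftfamily} and Lemma
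\ref{lem:apex}, exactly $t$ members of $\shift\A$ contain $1$. If $\tau$ is
in the shadow of the remaining $m-t$ members, then
$\tau\cup\{1\}\in\shift\A$. Theorem \ref{thm:KK} gives
$\kappa_r(m-t)\leq t$, and Lemma \ref{lem:translate} applies.
\end{proof}

\subsection{Semilattices and peelings}

Let $L$ be a finite meet-semilattice, graded so that its least element has
grade $0$ and each cover relation raises the grade by $1$. We call $L$ a
\emph{diamond semilattice} if every interval of length $2$ has at least two
middle elements. The elements of grade $r$ are the \emph{$r$-faces} of $L$,
and a set of them is an \emph{$r$-family}. The $1$-faces are
\emph{vertices}, and the elements covered by $\sigma$ are the \emph{sides} of
$\sigma$.

In a regular CW complex, the face poset is graded, every interval of length
$2$ has exactly two middle elements, and the coefficient of $\tau$ in
$d\sigma$ is $\pm1$ if $\tau$ is a side of $\sigma$ and $0$ otherwise
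\cite[Chapter V]{LundellWeingram}. The intersection property supplies meets.
Thus the faces of a cell complex form a diamond semilattice.

\begin{lem}\label{lem:diamond}
Let $\sigma$ be a face of a diamond semilattice.
\begin{enumerate}
\item For each vertex $v\leq\sigma$, some side of $\sigma$ does not lie above
$v$.
\item If $\eta<\sigma$, then some vertex lies below $\sigma$ but not below
$\eta$. Consequently, a face is determined by its vertices, and an $r$-face
has at least $r$ vertices.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on the grade of $\sigma$. Both parts are clear in grade at
most $1$.

(1) Take a side $\rho\geq v$ of $\sigma$, and by induction a side
$\eta\not\geq v$ of $\rho$. There is a second face $\tau\neq\rho$ strictly
between $\eta$ and $\sigma$. As $\tau\wedge\rho=\eta$, we have
$\tau\not\geq v$.

(2) The face $\sigma$ has at least two sides, so it has a side
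$\tau\not\leq\eta$. By induction, some vertex lies below $\tau$ but not below
$\tau\wedge\eta$, hence not below $\eta$. The consequences follow by applying
this to the meet of two faces with the same vertices, and to the steps of a
maximal chain below $\sigma$.
\end{proof}

\begin{defn}
Let $\A$ be an $r$-family with $r\geq1$. A \emph{peeling} in $\A$ is a
sequence $\sigma_1,\dots,\sigma_t$ of members of $\A$ such that each
$\sigma_i$ has a side $\tau_i$ with $\tau_i\not\leq\sigma_j$ for all $j>i$.
We write $\peel\A$ for the greatest length of a peeling in $\A$.
\end{defn}

\begin{lem}\label{lem:triangular}
If $\A$ is an $r$-family in a cell complex, then $\rank\A\geq\peel\A$.
\end{lem}

\begin{proof}
The rows $\tau_i$ and columns $\sigma_j$ of the matrix of $d$ form a
triangular submatrix with diagonal entries $\pm1$.
\end{proof}

For a vertex $v$ of $L$, the faces $\sigma\geq v$ again form a diamond
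semilattice $\link_Lv$, in which all grades are lowered by $1$. An $r$-family
$\A$ splits into the $(r-1)$-family $\link_\A v=\{\sigma\in\A:\sigma\geq v\}$
in $\link_Lv$ and the $r$-family
$\A\setminus v=\{\sigma\in\A:\sigma\not\geq v\}$ in $L$. There are two ways
to build a peeling from this splitting:

\begin{lem}\label{lem:recursion}
Let $\A$ be an $r$-family in a diamond semilattice, and let $v$ be a vertex.
\begin{enumerate}
\item If $r\geq1$, then $\peel\A\geq|\link_\A v|$.
\item If $r\geq2$, then $\peel\A\geq\peel(\link_\A v)+\peel(\A\setminus v)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For each $\sigma\in\link_\A v$, Lemma \ref{lem:diamond} provides a side
$\tau\not\geq v$. If $\tau$ were also below another member $\sigma'$ of
$\link_\A v$, we would have $\tau=\sigma\wedge\sigma'\geq v$. So the members
of $\link_\A v$, in any order, form a peeling in $\A$.

(2) Follow a peeling in $\link_\A v$ by a peeling in $\A\setminus v$. The
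sides used in the first lie above $v$, and therefore lie below no face of the
second.
\end{proof}

\section{Main theorem}\label{sec:main}

We must show that one of the two bounds in Lemma \ref{lem:recursion} is
always good enough. To do so we replace the deletion and the link by initial
segments of the same sizes, and glue these along a new vertex. The result is
a family of sets, to which algebraic shifting applies.

\begin{lem}\label{lem:glue}
If $r\geq2$ and $a,b\geq0$, then
\[
\mu_r(a+b)\leq\max\{\,b,\ \mu_r(a)+\mu_{r-1}(b)\,\}.
\]
\end{lem}

\begin{proof}
Let $\D=\C_r(a)$ and $\E=\C_{r-1}(b)$. Take a new vertex $w$, and set
\[
\G=\D\cup\{\tau\cup\{w\}:\tau\in\E\}.
\]
Lemma \ref{lem:simplicial} gives $\mu_r(a+b)\leq\rank\G$, so it suffices to
bound $\rank\G$ from above. Both $\partial\D$ and $\E$ are initial segments,
so one of them contains the other.

Suppose first that $\partial\D\subseteq\E$, and let $\sigma\in\D$. Every
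$r$-subset of $\sigma\cup\{w\}$ other than $\sigma$ is a member of $\G$
containing $w$. Since $dd(\sigma\cup\{w\})=0$, the boundaries of the $b$
members containing $w$ span $d\sigma$. Thus $\rank\G\leq b$.

Now suppose that $\E\subseteq\partial\D$. Let
\[
\G_0=\D\cup\{\tau\cup\{w\}:\tau\in\E,\ 1\in\tau\},
\]
so that $\rank\G_0\leq\mu_r(a)+\mu_{r-1}(b)$. Consider $\tau\in\E$ with
$1\notin\tau$. As $\tau\in\partial\D$ and $\D$ is shifted, we have
$\tau\cup\{1\}\in\D$. As $\E$ is shifted, we have
$(\tau\setminus\{i\})\cup\{1,w\}\in\G_0$ for every $i\in\tau$. Hence every
$r$-subset of $\tau\cup\{1,w\}$ other than $\tau\cup\{w\}$ lies in $\G_0$,
and $d(\tau\cup\{w\})$ is spanned by boundaries of members of $\G_0$. It
follows that $\rank\G=\rank\G_0$.
\end{proof}

\begin{thm}\label{thm:peel}
If $\A$ is an $r$-family in a diamond semilattice, where $r\geq1$, then
$\peel\A\geq\mu_r(|\A|)$.
\end{thm}

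\begin{proof}
We use induction on $r+|\A|$, over all diamond semilattices. The statement is
trivial if $\A$ is empty. If $r=1$ and $\A$ is nonempty, then both sides
equal $1$.

Otherwise, choose a vertex $v$ below some member of $\A$, and let
$a=|\A\setminus v|$ and $b=|\link_\A v|$. The inductive hypothesis applies to
$\A\setminus v$, which has fewer members, and to $\link_\A v$, which has
lower grade. By Lemmas \ref{lem:recursion} and \ref{lem:glue},
\[
\peel\A\geq\max\{\,b,\ \mu_r(a)+\mu_{r-1}(b)\,\}\geq\mu_r(a+b).\qedhere
\]
\end{proof}

\begin{rem}
Theorem \ref{thm:peel} does not involve a field, or even a chain complex. It
bounds the rank of every matrix whose nonzero entries are exactly at the
incidences between the members of $\A$ and their sides. Homology and shifting
are used only in the simplicial model $\G$.
\end{rem}

We can now prove Conjecture \ref{con:BK}, in a form that also respects
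subcomplexes:

\begin{thm}\label{thm:main}
Let $X$ be a regular CW complex with the intersection property, and let $F$
be any field. Then the face numbers of $X$ and its Betti numbers over $F$
satisfy \eqref{eq:BK}.

Moreover, one can assign to each such $X$ a shifted simplicial complex $S(X)$
with the same face numbers and Betti numbers, in such a way that
$S(Y)\subseteq S(X)$ whenever $Y$ is a subcomplex of $X$.
\end{thm}

\begin{proof}
Since $X$ has a vertex, $\chi_1=1$. Lemma \ref{lem:triangular} and Theorem
\ref{thm:peel}, applied to all the $r$-faces of $X$, give
\begin{equation}\label{eq:rank}
\chi_r\geq\mu_r(f_r)\qquad\text{for all }r\geq1.
\end{equation}
By Lemma \ref{lem:translate} this means that $\kappa_r(z_r)\leq\chi_r$, and
\eqref{eq:BK} follows from \eqref{eq:z}.

For the second statement, let $\B_0=\Z_0=\{\emptyset\}$, and for $r\geq1$ let
$\B_r=\C_r'(\chi_{r+1})$ and $\Z_r=\C_r'(z_r)$. Then $\B_r\subseteq\Z_r$ by
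\eqref{eq:z}, while $\partial\Z_r\subseteq\B_{r-1}$ by Theorem \ref{thm:KK}
and the inequality just proved. These inclusions, together with the
shiftedness of initial segments, show that
\[
S(X)=\bigcup_{r\geq0}\Big(\Z_r\cup\{\tau\cup\{1\}:\tau\in\B_r\}\Big)
\]
is a shifted simplicial complex. For $r\geq1$ it has $z_r+\chi_r=f_r$ faces
of size $r$, and by Lemma \ref{lem:apex} these have rank $\chi_r$. Its Betti
numbers are therefore those of $X$. Finally, neither the rank $\chi_r$ nor
the dimension $z_r$ of the cycle space can increase on passing to a
subcomplex.
\end{proof}

Since every simplicial complex is a cell complex, Theorem \ref{thm:BK}
supplies the converse:

\begin{cor}\label{cor:characterization}
There is a cell complex with face numbers $f$ and Betti numbers $\beta$ if
and only if \eqref{eq:BK} holds. The same is true for polyhedral complexes.
\end{cor}

\section{Applications}\label{sec:apps}

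Kalai \cite{Kalai85} proved that an acyclic simplicial complex has the face
numbers of a cone. If a cell complex $X$ is acyclic, then $\B_r=\Z_r$ for all
$r$, so that $S(X)$ is a cone. We obtain:

\begin{cor}\label{cor:acyclic}
If a cell complex $X$ is acyclic over some field, then there is a simplicial
complex $\Delta$ (possibly $\{\emptyset\}$) such that
\[
\sum_{r\geq0}f_r(X)\,t^r=(1+t)\sum_{r\geq0}f_r(\Delta)\,t^r.
\]
\end{cor}

Here are two sources of such complexes.
\begin{enumerate}
\item The faces of a convex polytope, including the polytope itself, form an
acyclic cell complex. Thus, for a polytope with $f_1$ vertices, $f_2$ edges,
and so on, the alternating sums
\[
f_1-1,\quad f_2-f_1+1,\quad f_3-f_2+f_1-1,\quad\dots
\]
satisfy the Kruskal-Katona inequalities.
\item A complex that supports a cellular resolution of a monomial ideal $I$
in a polynomial ring $R$ is acyclic \cite{BayerSturmfels}. So if the minimal
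free resolution of $R/I$ is supported on a cell complex, then the ranks of
its free modules are the face numbers of a simplicial cone. Realizations of
this kind were studied by Hibi, Kimura, and Murai \cite{HKM}.
\end{enumerate}

We next bound the Betti numbers in terms of the face numbers. Because
peelings lift to covering spaces, the bound controls these as well.

\begin{cor}\label{cor:maxbetti}
Let $X$ be a cell complex with face numbers $f$, and put
$M_r=f_r-\mu_r(f_r)-\mu_{r+1}(f_{r+1})$.
\begin{enumerate}
\item We have $\beta_r(X)\leq M_r$ for all $r\geq1$, and one simplicial
complex with face numbers $f$ attains all of these bounds.
\item If $X'$ is an $N$-sheeted covering space of $X$, then
$\beta_r(X')\leq NM_r$ for all $r\geq2$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The bound follows from \eqref{eq:z} and \eqref{eq:rank}. By Theorem
\ref{thm:KK} applied to $S(X)$, the families $\C_r(f_r)$ form a simplicial
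complex, and there equality holds in \eqref{eq:rank}.

(2) A nonempty face of $X$ is a ball, so it has $N$ disjoint lifts. These
lifts make $X'$ a regular CW complex. For $r\geq2$, take a peeling
$\sigma_1,\dots,\sigma_t$ among the $r$-faces of $X$. Replace each $\sigma_i$
by its $N$ lifts, each paired with the lift of $\tau_i$ that it contains. As
in Lemma \ref{lem:triangular}, we obtain a nonsingular triangular submatrix
of order $Nt$. Hence $\chi_r(X')\geq N\mu_r(f_r)$ for $r\geq2$ by Theorem
\ref{thm:peel}, while $f_r(X')=Nf_r$.
\end{proof}

\medskip

When $f_r$ is a binomial coefficient, we can also say which complexes are
extremal. We use Lov\'asz's form of Theorem \ref{thm:KK}
\cite[Problem 13.31]{Lovasz}: if $m=\binom{y}{r}$ for a real $y\geq r$, then
$\kappa_r(m)\geq\binom{y}{r-1}$.

\begin{lem}\label{lem:lovasz}
If $\A$ is an $r$-family in a diamond semilattice, and $|\A|=\binom{x}{r}$
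for a real $x\geq r\geq1$, then $\peel\A\geq\binom{x-1}{r-1}$.
\end{lem}

\begin{proof}
Let $t=\peel\A$ and $z=|\A|-t$, and suppose that $t<\binom{x-1}{r-1}$. Then
$z>\binom{x-1}{r}\geq0$, so $z=\binom{y}{r}$ with $y\geq r$ and $y>x-1$. By
Theorem \ref{thm:peel} and Lemma \ref{lem:translate},
$t\geq\kappa_r(z)\geq\binom{y}{r-1}\geq\binom{x-1}{r-1}$, a contradiction.
\end{proof}

By a \emph{vertex of $\A$} we mean a vertex below some member of $\A$.

\begin{prop}\label{prop:equality}
Let $n>r\geq2$ be integers, and let $\A$ be an $r$-family in a diamond
semilattice $L$ with $|\A|=\binom{n}{r}$ and $\peel\A\leq\binom{n-1}{r-1}$.
Then $\A$ has exactly $n$ vertices, and the vertex sets of its members are
exactly the $r$-subsets of these.
\end{prop}

\begin{proof}
We fix $r$ and use induction on $n$. Write $U=\binom{n-1}{r-1}$. Let $v$ be
any vertex of $\A$, and let $a=|\A\setminus v|$ and $b=|\link_\A v|$. Lemma
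\ref{lem:recursion}(1) gives $1\leq b\leq U$.

We first show that $b=U$. If not, then $a=\binom{x}{r}$ with $n-1<x<n$, and
$b=\binom{y}{r-1}$ with $r-1\leq y<n-1$. Put $u=\binom{x-1}{r-1}$, so that
$b=(nU-xu)/r$. By Lemmas \ref{lem:recursion}(2) and \ref{lem:lovasz},
\[
\peel\A\geq u+\frac{(r-1)b}{y}>u+\frac{(r-1)b}{n-1}
=\frac{g(x)+(r-1)nU}{r(n-1)},
\]
where $g(x)=\binom{x-1}{r-1}\big(r(n-1)-(r-1)x\big)$. On the interval
$[n-1,n]$ the function $g$ is a product of positive affine functions, so it
is log-concave. It takes the value $(n-r)U$ at both endpoints. Thus
$g(x)\geq(n-r)U$, and we reach the contradiction $\peel\A>U$.

So every vertex of $\A$ lies below exactly $U$ members, and
$a=\binom{n-1}{r}$. The lower bounds that Lemma \ref{lem:lovasz} gives for
the deletion and the link now add up to $U$. By Lemma \ref{lem:recursion}(2)
both are attained:
\[
\peel(\A\setminus v)=\binom{n-2}{r-1},\qquad
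\peel(\link_\A v)=\binom{n-2}{r-2}<U.
\]
No other vertex lies below the same members of $\A$ as $v$. For if one did,
then the meet of these members would be strictly above $v$. Some vertex of
$\link_Lv$ would then lie below all of them, and Lemma
\ref{lem:recursion}(1) would give $\peel(\link_\A v)\geq U$.

It follows that $\A$ has at most $n$ vertices. Indeed, if $n=r+1$, then each
vertex misses exactly one of the $n$ members, and different vertices miss
different members. If $n>r+1$, then every vertex of $\A$ other than $v$ is a
vertex of $\A\setminus v$, which has $n-1$ vertices by induction.

There are therefore at most $nU=r|\A|$ incidences between vertices and
members of $\A$. By Lemma \ref{lem:diamond}(2) each member has at least $r$
vertices, so each has exactly $r$, and there are exactly $n$ vertices. The
same lemma shows that the $\binom{n}{r}$ vertex sets are distinct.
\end{proof}

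\begin{cor}\label{cor:extremal}
Let $n>r\geq2$ be integers. If a cell complex $X$ has
$f_r(X)\leq\binom{n}{r}$, then $\beta_r(X)\leq\binom{n-1}{r}$. If equality
holds, then the $r$-faces of $X$ generate a subcomplex isomorphic to the
$(r-1)$-dimensional skeleton of a simplex with $n$ vertices.
\end{cor}

\begin{proof}
Suppose that $\beta_r\geq\binom{n-1}{r}$. Then $z_r\geq\binom{n-1}{r}$, so
$\chi_r\geq\kappa_r(z_r)\geq\binom{n-1}{r-1}$ by Theorem \ref{thm:main}.
Since $z_r+\chi_r\leq\binom{n}{r}$, all of these are equalities. By Lemma
\ref{lem:triangular}, Proposition \ref{prop:equality} applies to the
$r$-faces of $X$. It remains to observe that an $r$-face with exactly $r$
vertices is combinatorially a simplex. Indeed, by Lemma \ref{lem:diamond} any
$r-1$ of its vertices form the vertex set of a side, and we may continue by
induction.
\end{proof}

\section{Further questions}\label{sec:questions}

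For simplicial complexes, Theorem \ref{thm:BK} has an explanation inside the
complex itself. In the acyclic case it reads as follows; the general case is
due to Duval \cite{Duval}.

\begin{thm}[Stanley \cite{Stanley}]\label{thm:stanley}
An acyclic simplicial complex $\Delta$ has a subcomplex $\Delta'$ and a
bijection $\eta:\Delta'\to\Delta\setminus\Delta'$ such that each $\tau$ is a
side of $\eta(\tau)$.
\end{thm}

Does Theorem \ref{thm:stanley} hold for cell complexes? Corollary
\ref{cor:acyclic} shows that the face numbers required of $\Delta'$ are those
of a complex, but our proof does not locate such a complex inside $X$.

The peelings of Theorem \ref{thm:peel} are chosen in each dimension
separately. Can they be chosen together, so as to give a discrete Morse
matching with at most $M_r$ critical $r$-faces for every $r$?

\bigskip

We finish with three examples showing that natural strengthenings of Theorem
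\ref{thm:main} are false.

\begin{example}
The intersection property cannot be dropped. A circle with two vertices and
two edges is a regular CW complex with $\chi_2=\beta_2=1$, but
$\kappa_2(1)=2$.
\end{example}

\begin{example}
Algebraic shifting preserves depth, a fact which is essential in
\cite{Woodroofe}. No simplicial model for cell complexes can preserve both
depth and face numbers. A solid square is Cohen-Macaulay, yet a simplicial
complex with four vertices, four edges and one triangle is not even pure.
\end{example}

\begin{example}
Betti numbers over a field cannot be replaced by integral homology. The cell
complex dual to the six-vertex triangulation of the projective plane consists
of six pentagons, and its first homology group is $\mathbb{Z}/2$. On the
other hand, a $2$-dimensional simplicial complex with six triangles has
torsion-free homology.

To see this, note that the triangles have rank at least $\mu_3(6)=5$ over
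every field. Torsion would therefore require a nonzero cycle modulo some
prime, but no nonzero rational cycle. In the support of such a cycle every
edge lies in at least two triangles. So there are at most nine edges, and
some vertex has degree exactly $3$. Subtracting a multiple of the boundary of
a tetrahedron removes this vertex, and leaves a cycle with at most four
triangles. That cycle is zero or is supported on the boundary of a
tetrahedron. Hence the original support is the boundary of a tetrahedron or
of a triangular bipyramid, and each of these carries a rational cycle.
\end{example}

\end{document}
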